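\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}
\usepackage[nameinlink,capitalize,noabbrev]{cleveref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{que}{Question}[section]
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title[CscK metrics on Calabi-Yau fibrations]
{Constant Scalar Curvature K\"ahler Metrics on Calabi-Yau Fibrations with Singular Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

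\begin{document}

\begin{abstract}
For a Calabi-Yau fibration of a projective manifold, with arbitrary singular
fibres and a normal base of any dimension, we prove that the coercivity
threshold of the K-energy in adiabatic classes converges to that of the twisted
K-energy of the base. Hence coercivity on the base produces constant scalar
curvature K\"ahler metrics on the total space. We also compute the adiabatic
limit of the delta invariant for every fibration. This extends theorems of
Hattori from curves to bases of arbitrary dimension. The proofs rest on
Monge-Amp\`ere estimates that stay uniform as the volume tends to zero.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Constant scalar curvature K\"ahler (cscK) metrics are the critical points of
the Mabuchi K-energy. By Chen-Cheng \cite{CC21} they exist whenever the
K-energy is coercive, but coercivity is hard to verify on a given manifold. One
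of the few general constructions starts from a fibration and looks for cscK
metrics in classes where the fibres are small. It was developed by Hong
\cite{Hon99}, Fine \cite{Fin04,Fin07} and Dervan-Sektnan \cite{DS21}. These
authors perturb an approximate solution, and they need the fibration to be a
submersion.

Let \(X\) be a projective manifold of dimension \(n\). By a \emph{fibration} we
mean a surjective morphism \(f:X\to Y\) with connected fibres onto a normal
projective variety of dimension \(k\), where \(0<k<n\). Given an ample
\(\mathbb Q\)-line bundle \(L\) on \(Y\) and a K\"ahler form \(\omega\) on
\(X\), the \emph{adiabatic classes} are
\[
\beta_t:=f^*c_1(L)+t\{\omega\},\qquad 0<t\ll1 .
\]
We call \(f\) a \emph{Calabi-Yau fibration} if \(K_X\equiv f^*D\) for a
\(\mathbb Q\)-Cartier divisor \(D\) on \(Y\).

Such fibrations usually have singular fibres, and existence results are known
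in two situations. When \(D=L\), the classes \(\beta_t\) contain cscK metrics by
Jian-Shi-Song \cite{JSS19}; see \cite{SD22,Son20} for nef \(K_X\) and
\cite{FL26} for the limiting geometry. In that case no stability condition is
needed. In general the base carries an obstruction. Following Dervan-Ross
\cite{DR19}, Hattori \cite{Hat22} showed that adiabatic K-semistability of
\(X\) forces a twisted K-semistability of \(Y\). When \(Y\) is a curve, he also
proved that twisted K-stability of \(Y\) yields cscK metrics in \(\beta_t\). To
our knowledge, the corresponding problem for \(\dim Y\ge2\) has remained open.

\begin{que}\label{que:main}
Does stability of the twisted base of a Calabi-Yau fibration, of any dimension
and with any singular fibres, imply that \(\beta_t\) contains a cscK metric for
all small \(t\)?
\end{que}

We answer this affirmatively, with stability understood as coercivity. Choose a
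smooth form \(\chi\in c_1(D)\) on \(Y\) and a volume form \(\mu\) of mass one on
\(X\) with \(\Ric\mu=-f^*\chi\). The twisted K-energy of the base is
\[
M_Y(\psi):=\Ent\bigl(\MA(\psi)\,|\,f_*\mu\bigr)+J_\chi(\psi);
\]
the notation is explained in \Cref{sec:prelim}. Over the regular values of
\(f\), its Euler-Lagrange equation is Fine's equation
\(S(\omega_\psi)-\operatorname{tr}_{\omega_\psi}\omega_{\rm WP}={\rm const}\).
Let \(\sigma(Y,L)\) be the supremum of the real numbers \(\sigma\) for which
\(M_Y-\sigma(I-J)\) is bounded below. Define \(\sigma(X,\beta_t)\) in the same
way from the K-energy of \(\beta_t\).

\begin{theorem}[Adiabatic limit of the coercivity threshold]\label{thm:A}
Let \(f:X\to Y\) be a Calabi-Yau fibration. For every \(L\) and \(\omega\) as
above,
\[
\lim_{t\to0}\sigma(X,\beta_t)=\sigma(Y,L).
\]
If \(\sigma(Y,L)>0\), then \(\beta_t\) contains a cscK metric for all small
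\(t\). If \(\sigma(Y,L)<0\), then \(\beta_t\) contains no cscK metric for small
\(t\).
\end{theorem}

Our second result needs no assumption on \(K_X\). For a prime divisor \(F\)
over \(X\), let \(A_X(F)\) be its log discrepancy, and let \(S_L(F)\) be the
expected vanishing order along \(F\) of pulled-back sections of \(L\). Put
\[
\delta(f,L):=\inf_F\frac{A_X(F)}{S_L(F)} .
\]

\begin{theorem}[Adiabatic limit of the delta invariant]\label{thm:B}
For every fibration \(f:X\to Y\) there is \(C>0\) such that, for small \(t\),
\[
\left|\frac1{\delta(X,\beta_t)}-\frac1{\delta(f,L)}\right|\le Ct .
\]
\end{theorem}

For a curve and \(\deg L=1\), the limit \(\delta(f,L)\) equals
\(2\inf_y\operatorname{lct}(X;f^*y)\), as found in \cite{Hat22}. Together the
two theorems give an algebraic criterion.

\begin{corollary}\label{cor:C}
If \(K_X\equiv a f^*L\) with \(a\in\mathbb Q\), then
\(\sigma(Y,L)=\delta(f,L)+a\). In particular, suppose that \(-K_X\) is
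semiample of Iitaka dimension \(0<k<n\), and write
\(-K_X\sim_{\mathbb Q}f^*L\). For small \(t\), the class
\(c_1(X)+t\{\omega\}\) contains a cscK metric if \(\delta(f,L)>1\), and contains
none if \(\delta(f,L)<1\).
\end{corollary}

The borderline case \(\sigma(Y,L)=0\) is not decided here. Outside the setting
of \Cref{cor:C}, we do not translate the condition \(\sigma(Y,L)>0\) into
algebraic K-stability.

The main difficulty is that the volume of \(\beta_t\) tends to zero. We deal
with it by an idea from the proof of the ceiling conjecture by
Pang-Sun-Wang-Zhou \cite[Section~5]{PSWZ26}. They divide a Monge-Amp\`ere
measure by its vanishing total mass and expand it by multilinearity. They then
use the contact set of a rooftop envelope to turn a bound on its tail into abound on the potential. The resulting estimates do not depend on the mass. In
\Cref{sec:uniform} we apply this scheme to the classes \(\beta_t\). It allows
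us to truncate every potential at a depth proportional to its entropy, at a
small cost. As in \cite[Section~3]{PSWZ26}, truncation then absorbs the
singular error terms.

The second ingredient replaces a potential on \(X\) by a potential on \(Y\). We
use Demailly's Bergman kernel approximation \cite{Dem92} at level \(1/t\) and
expand the sections in a fixed generic frame of a direct image. A determinant
on a fibre product controls the error across all singular fibres at once.

The paper is organized as follows. \Cref{sec:prelim} fixes notation and states
the results we quote. \Cref{sec:uniform} contains the estimates independent of
the volume, and \Cref{sec:descent} the descent of potentials. We prove
\Cref{thm:A} in \Cref{sec:threshold}. In \Cref{sec:delta} we prove
\Cref{thm:B} and \Cref{cor:C}, and give an example over \(\mathbb P^2\).

\section{Preliminaries}\label{sec:prelim}

We use \(dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\) and
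\(\Ric\mu=-dd^c\log\mu\). For standard facts on quasi-plurisubharmonic
functions we refer to \cite{GZ17}.

\subsection{The setting}

Let \(f:X\to Y\) be any fibration, and put \(m:=n-k\). After rescaling, we may
assume that \(L\) is a line bundle. Fix a smooth metric on \(L\) whose curvature
\(\omega_Y\) is K\"ahler, and set
\[
\theta:=f^*\omega_Y,\qquad \theta_t:=\theta+t\omega,\qquad
V_t:=\int_X\theta_t^n,\qquad V_Y:=\int_Y\omega_Y^k .
\]
Fix a smooth positive volume form \(\mu\) of mass one on \(X\), and put
\(\mu_Y:=f_*\mu\). Fix also a form \(\chi\) on \(Y\) that is a real combination
of curvature forms of smooth Hermitian line bundles. Functions and forms on
\(Y\) are identified with their pull-backs. Throughout, \(0<t\le1/2\). The
constants \(C,c>0\) depend only on the fixed data, and in particular not on
\(t\), unless written \(C_t\).

Let \(Y_0\subset Y_{\rm reg}\) be a Zariski dense open set over which \(f\) is a
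submersion, and let \(v:=\int_{X_y}\omega^m\) for \(y\in Y_0\). Consider
products whose factors are \(\chi\) or currents \(\omega_Y+dd^cu\) with \(u\) a
bounded \(\omega_Y\)-psh function. They do not charge analytic sets, so they can
be computed over \(Y_0\). Hence products of more than \(k\) factors vanish on
\(X\), and a product \(\Theta\) of \(k\) factors satisfies
\begin{equation}\label{eq:push}
f_*(\Theta\wedge\omega^m)=v\,\Theta .
\end{equation}

Let \(\lambda:=\theta^k\wedge\omega^m/(vV_Y)\), a probability measure. The
function \(d\lambda/d\mu\) is locally comparable to the sum of the squared
moduli of the \(k\times k\) Jacobian minors of \(f\). A small negative power of
it is therefore integrable. By H\"older's inequality,
\begin{equation}\label{eq:mulambda}
\mu(G)\le C\lambda(G)^c\quad\text{for all Borel sets }G\subset X,
\end{equation}
and \(\mu_Y\) has density in \(L^{1+c}(\omega_Y^k)\).

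\subsection{Energy functionals}

Let \((Z,\alpha)\) denote either \((X,\theta_t)\) or \((Y,\omega_Y)\). Write
\(d=\dim Z\), \(V=\int_Z\alpha^d\) and \(\alpha_u=\alpha+dd^cu\). Let
\(\mathcal P(Z)\) be the set of bounded \(\alpha\)-psh functions. On \(Y\) one
may compute on a resolution, where \(\alpha\) becomes semipositive and big. For
\(u,w\in\mathcal P(Z)\), put \(\MA(u):=\alpha_u^d/V\) and
\begin{gather*}
E(u):=\int_0^1\!\!\int_Zu\,\MA(su)\,ds,\qquad
I(u,w):=\int_Z(u-w)\bigl(\MA(w)-\MA(u)\bigr),\\
J_\chi(u):=\frac1V\int_0^1\!\!\int_Z u\,
\bigl(d\,\chi\wedge\alpha_{su}^{d-1}-c_\chi\alpha_{su}^d\bigr)\,ds,\qquad
c_\chi:=\frac dV\int_Z\chi\wedge\alpha^{d-1}.
\end{gather*}
We write \(e(u):=E(u)-\int_Zu\,\MA(u)\ge0\) for Aubin's functional \(I-J\).
One has \(e=J_\alpha\). Subscripts \(t\) and \(Y\) distinguish the two spaces.

The functional \(E\) is nondecreasing and concave. We shall use the following
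classical inequalities \cite[Section~1]{BBEGZ19}:
\begin{gather}
E(w)-E(u)\le\int_Z(w-u)\,\MA(u)-\frac{I(u,w)}{d+1},\label{eq:concave}\\
-E(u)\le\int_Z(-u)\,\MA(u)\le-(d+1)E(u)\qquad\text{if }u\le0 .\label{eq:Ecomp}
\end{gather}
By \eqref{eq:concave}, the functional \(w\mapsto E(w)-\int w\,\MA(u)\) attains
its maximum \(e(u)\) at \(w=u\). If \(\sup_Y\psi=0\), then
\(-E_Y(\psi)\le k\,e_Y(\psi)+C\). Since \(\pm\chi\le C\omega_Y\), it follows
that
\begin{equation}\label{eq:Jbound}
|J_{Y,\chi}|\le C(e_Y+1)\quad\text{on }\mathcal P(Y).
\end{equation}

\begin{theorem}[{\cite[Theorem~1.8, Lemma~1.9]{BBEGZ19}}]\label{thm:BBEGZ}
There is \(C_d\), depending only on \(d\), such that for all
\(u,w,h\in\mathcal P(Z)\) one has \(I(u,w)\le C_d(I(u,h)+I(h,w))\) and
\[
\frac1V\int_Zd(u-w)\wedge d^c(u-w)\wedge\alpha_h^{d-1}
\le C_d\,I(u,w)^{2^{1-d}}\max\{I(u,h),I(w,h)\}^{1-2^{1-d}} .
\]
\end{theorem}

\subsection{Entropy and coercivity thresholds}

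For a probability measure \(\nu\) on \(X\), let
\(\Ent(\nu|\mu):=\int\log\frac{d\nu}{d\mu}\,d\nu\in[0,+\infty]\). Entropy does
not increase under push-forward, and
\begin{equation}\label{eq:young}
\int_Xg\,d\nu\le\Ent(\nu|\mu)+\log\int_Xe^g\,d\mu
\end{equation}
for measurable \(g\ge0\). The uniform Skoda estimate gives
\begin{equation}\label{eq:skoda}
\int_Xe^{-cu}\,d\mu\le C\qquad
\text{for }u\in\PSH(X,\theta+\omega),\ \sup_Xu=0 .
\end{equation}
For these \(u\) we therefore have
\begin{equation}\label{eq:entbound}
\int_X(-u)\,d\nu\le C\bigl(1+\Ent(\nu|\mu)\bigr).
\end{equation}
This covers all normalized \(\theta_t\)-psh and \(\omega_Y\)-psh functions.

For smooth \(\varphi\) with \(\theta_t+dd^c\varphi>0\), and for
\(\psi\in\mathcal P(Y)\), set
\[
M_t(\varphi):=\Ent(\MA_t(\varphi)|\mu)+J_{t,\chi}(\varphi),\qquad
M_Y(\psi):=\Ent(\MA_Y(\psi)|\mu_Y)+J_{Y,\chi}(\psi).
\]
Let \(\sigma_t(\chi)\) be the supremum of the \(\sigma\in\mathbb R\) for which
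\(M_t-\sigma e_t\) is bounded below, and define \(\sigma_Y(\chi)\) likewise. If
\(\Ric\mu=-f^*\chi\), then \(M_t\) is the K-energy of \(\beta_t\) up to a
constant, by the Chen-Tian formula \cite{Che00}. In that case
\(\sigma_t(\chi)=\sigma(X,\beta_t)\) and \(\sigma_Y(\chi)=\sigma(Y,L)\).

\begin{theorem}[\cite{CC21,BB17}]\label{thm:CC}
If \(\sigma(X,\beta_t)>0\), then \(\beta_t\) contains a cscK metric. If
\(\beta_t\) contains a cscK metric, then its K-energy is bounded below, so
\(\sigma(X,\beta_t)\ge0\).
\end{theorem}

\begin{theorem}[{\cite[Theorem~4.1]{EGZ09}}]\label{thm:EGZ}
Every probability measure on \(Y\) with density in \(L^p(\omega_Y^k)\),
\(p>1\), equals \(\MA_Y(\psi)\) for some \(\psi\in\mathcal P(Y)\).
\end{theorem}

\subsection{Envelopes and extension of sections}

For a bounded upper semicontinuous function \(h\) on \(Z\), let \(P(h)\) be the
largest \(\alpha\)-psh function below \(h\).

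\begin{theorem}[\cite{DDL25}]\label{thm:contact}
If \(h\) is bounded, upper semicontinuous and quasi-continuous, then
\(\MA(P(h))\) is carried by \(\{P(h)=h\}\). If \(u\le w\) belong to
\(\mathcal P(Z)\), then \(\MA(u)\le\MA(w)\) on \(\{u=w\}\).
\end{theorem}

The next statement is the usual uniform consequence of the Ohsawa-Takegoshi
theorem. One extends from a point to a coordinate ball, cuts off, and solves
\(\bar\partial\) with a logarithmic pole at the point.

\begin{theorem}[see {\cite[Chapters~13 and 14]{Dem12}}]\label{thm:OT}
There are an ample Hermitian line bundle \(H\) on \(X\) and \(C>0\) with the
following property. Let \(p\ge1\) be an integer, \(w\in\PSH(X,p\theta+\omega)\)
and \(w(x)>-\infty\). Then some \(s\in H^0(X,f^*L^p\otimes H)\) satisfies
\[
|s(x)|^2=e^{w(x)},\qquad\int_X|s|^2e^{-w}\,d\mu\le C .
\]
\end{theorem}

\subsection{Delta invariants}\label{subsec:delta}

Let \(F\) be a prime divisor on a smooth model \(\pi:X'\to X\). For \(x\ge0\),
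put
\begin{align*}
a_t(x)&:=V_t^{-1}\vol(\pi^*\beta_t-x\{F\}),\\
a_Y(x)&:=V_Y^{-1}\limsup_{j\to\infty}\frac{k!}{j^k}
\dim\{s\in H^0(Y,L^j):\ord_F(f^*s)\ge jx\}.
\end{align*}
Set \(S_t(F):=\int_0^\infty a_t\) and \(S_L(F):=\int_0^\infty a_Y\). The delta
invariant \cite{FO18,BJ20} is \(\delta(X,\beta_t)=\inf_FA_X(F)/S_t(F)\).

The restriction of \(\ord_F\) to \(\mathbb C(Y)\) is either trivial or equal to
\(b\ord_{F'}\) for a prime divisor \(F'\) over \(Y\)
\cite[Lemma~4.1]{BHJ17}. In the first case \(S_L(F)=0\). In the second,
\(S_L(F)\) is \(b\) times the usual expected vanishing order of \(L\) along
\(F'\). For a Calabi-Yau fibration, \(\delta(f,L)\) is thus the delta invariant
of \(Y\) twisted by the discriminant b-divisor of the canonical bundle formula
\cite{Amb04}.

We write \(\ord_F(u)\) for the generic Lelong number of a quasi-psh function,
normalized by \(\ord_F(\log|s|^2)=\ord_F(s)\). For unbounded potentials,
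\(\MA\) denotes the normalized non-pluripolar product. The analytic description
of volumes \cite{Bou02,BEGZ10} gives, with \(\sup\emptyset=0\),
\begin{equation}\label{eq:volumes}
a_t(x)=\sup_{\substack{\varphi\in\PSH(X,\theta_t)\\ \ord_F(\varphi)\ge x}}
\int_X\MA_t(\varphi),\qquad
a_Y(x)=\sup_{\substack{u\in\PSH(Y,\omega_Y)\\ \ord_F(u)\ge x}}\int_Y\MA_Y(u).
\end{equation}
We also use monotonicity of masses \cite{WN19}: if \(u\le w+O(1)\) are
potentials in the same K\"ahler class, the non-pluripolar mass of \(u\) is at
most that of \(w\).

\begin{theorem}[\cite{Zha21,Zha24}]\label{thm:Zhang}
If \(\beta_t\) is the class of an ample \(\mathbb R\)-line bundle, then
\(\sigma_t(0)=\delta(X,\beta_t)\).
\end{theorem}

\section{Estimates independent of the volume}\label{sec:uniform}

We prove three lemmas. The first is the analogue, for the classes \(\beta_t\),
of the normalized expansion in Step~2 of the proof of
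\cite[Theorem~5.1]{PSWZ26}.

\begin{lemma}\label{lem:binomial}
Let \(u\in\mathcal P(Y)\) and \(R:=\sup_Y|u|\).
\begin{enumerate}
\item[\textup{(i)}]
\(|E_t(u)-E_Y(u)|+|J_{t,\chi}(u)-J_{Y,\chi}(u)|\le CtR\).
\item[\textup{(ii)}] For each quasi-psh function \(\rho\le0\) on \(X\) there is
\(C_\rho\) such that \(\int_X(-\rho)\MA_t(u)\le C_\rho(1+R)\).
\item[\textup{(iii)}] \(\MA_t(0)\le C\mu\).
\end{enumerate}
\end{lemma}

\begin{proof}
Since \(\theta_u^{k+1}=0\), multilinearity gives
\begin{equation}\label{eq:expand}
\MA_t(u)=\sum_{j=0}^k\binom nj\frac{t^{n-j}}{V_t}\,\theta_u^j\wedge\omega^{n-j},
\qquad V_t=\binom nk t^m vV_Y\bigl(1+O(t)\bigr).
\end{equation}
The coefficients in this sum are bounded, which proves (iii). They are \(O(t)\)
for \(j<k\), and the mass of \(\theta_u^j\wedge\omega^{n-j}\) is independent of
\(u\). By \eqref{eq:push}, \(f_*\MA_t(u)-\MA_Y(u)\) has total variation at most
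\(Ct\).

Expand \(n\chi\wedge(\theta_u+t\omega)^{n-1}/V_t\) in the same way. As
\(n\binom{n-1}{k-1}=k\binom nk\), its push-forward differs from
\(k\chi\wedge(\omega_Y+dd^cu)^{k-1}/V_Y\) by at most \(Ct\) in total variation.
In particular \(c_{t,\chi}=c_{Y,\chi}+O(t)\). Applying these bounds to \(su\)
and integrating in \(s\) gives (i).

For (ii), choose a K\"ahler form \(\Omega\ge\theta+\omega\) with
\(\rho\in\PSH(X,\Omega)\). By \eqref{eq:expand},
\(\MA_t(u)\le C(\Omega+dd^cu)^n\). The Chern-Levine-Nirenberg inequality
\cite[Proposition~3.1]{GZ05} bounds \(\int(-\rho)(\Omega+dd^cu)^n\) by
\(\int(-\rho)\Omega^n+2nR\int\Omega^n\).
\end{proof}

The second lemma turns a normalized tail bound into a pointwise bound.
Envelopes of the form used here appear in \cite{DGL21,DDL25} and
\cite[Lemma~3.1]{PSWZ26}.

\begin{lemma}\label{lem:truncation}
Let \(u\in\mathcal P(Z)\) with \(u\le0\), let \(b\ge1\), and let
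\(R>b^d\int_Z(-u)\MA(u)\). Then there is \(\xi\in\mathcal P(Z)\) with
\(\sup_Z\xi=0\) and
\[
(-R-u)_+\le-\xi/b .
\]
\end{lemma}

\begin{proof}
Put \(h:=\min\{b(u+R),0\}\) and \(\xi:=P(h)\). Constants are \(\alpha\)-psh, so
\(\xi\) is bounded. The inequality is a restatement of \(\xi\le h\). It remains
to show that \(\sup_Z\xi=0\).

Suppose that \(\sup_Z\xi<0\). By \Cref{thm:contact}, \(\MA(\xi)\) is then
carried by
\[
G:=\{\xi/b=u+R\}\subset\{u<-R\}.
\]
The function \(\xi/b\le u+R\) is \(\alpha\)-psh, and
\(\alpha_\xi\le b\,\alpha_{\xi/b}\). The second part of \Cref{thm:contact} gives
\[
1=\int_G\MA(\xi)\le b^d\int_G\MA(\xi/b)\le b^d\int_{\{u<-R\}}\MA(u)
\le\frac{b^d}R\int_Z(-u)\MA(u)<1,
\]
a contradiction.
\end{proof}

The third lemma is a uniform H\"older estimate for the twisted energy.

\begin{lemma}\label{lem:holder}
Let \(u,w\in\mathcal P(Z)\) satisfy \(\sup_Zu=\sup_Zw=0\) and
\(-E(u),-E(w)\le K\). Then
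\[
|J_\chi(u)-J_\chi(w)|\le C+C\,I(u,w)^{2^{-d}}K^{1-2^{-d}} .
\]
\end{lemma}

\begin{proof}
Let \(\mathcal K:=\{h\in\mathcal P(Z):h\le0,\ -E(h)\le K\}\). This set is
convex, contains \(0\), and is stable under maxima. By \eqref{eq:Ecomp},
\(I(h,0)\le(d+1)K\) on \(\mathcal K\). By \Cref{thm:BBEGZ}, \(I\le CK\) on
\(\mathcal K\times\mathcal K\).

Let \(u_1,u_2,h\in\mathcal K\), and put
\(T:=\sum_{j<d}\alpha_h^j\wedge\alpha^{d-1-j}\le2^{d-1}\alpha_{h/2}^{d-1}\).
Integration by parts, the Cauchy-Schwarz inequality and \Cref{thm:BBEGZ} give
\begin{align*}
\left|\int_Z(u_1-u_2)\bigl(\MA(h)-\MA(0)\bigr)\right|
&\le I(h,0)^{1/2}
\left(\frac1V\int_Zd(u_1-u_2)\wedge d^c(u_1-u_2)\wedge T\right)^{1/2}\\
&\le C\,I(u_1,u_2)^{2^{-d}}K^{1-2^{-d}} .
\end{align*}
Set \(g:=\max(u,w)\). Then \(|u-w|=(g-u)+(g-w)\), and plurifine locality gives
\(I(u,w)=I(u,g)+I(w,g)\). We also have \(\MA(0)\le C\mu\) on \(X\), and
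\(\MA(0)=f_*\lambda\le C\mu_Y\) on \(Y\). Hence \(\int|u-w|\MA(0)\le C\) by
\eqref{eq:skoda}. Consequently
\begin{equation}\label{eq:L1h}
\int_Z|u-w|\,\MA(h)\le C+C\,I(u,w)^{2^{-d}}K^{1-2^{-d}},\qquad h\in\mathcal K .
\end{equation}
Finally, with \(h_s:=su+(1-s)w\),
\[
J_\chi(u)-J_\chi(w)=\frac1V\int_0^1\!\!\int_Z(u-w)
\bigl(d\,\chi\wedge\alpha_{h_s}^{d-1}-c_\chi\alpha_{h_s}^d\bigr)\,ds .
\]
Since \(\theta\le\theta_t\), we have \(\pm\chi\le C\alpha\) and
\(|c_\chi|\le C\) uniformly in \(t\). The measure in parentheses is therefore
dominated by \(CV\MA(h_s/2)\), and \eqref{eq:L1h} concludes the proof.
\end{proof}

\section{Descent of potentials to the base}\label{sec:descent}

Let \(H\) be given by \Cref{thm:OT}, and let \(r\) be the rank of the
torsion-free sheaf \(f_*H\). For \(q\) large, choose
\[
g_1,\dots,g_r\in H^0(X,f^*L^q\otimes H)
\]
that form a basis of \(f_*H\otimes L^q\) at the generic point of \(Y\). They
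define an injection \((L^{-q})^{\oplus r}\to f_*H\) with torsion cokernel. This
cokernel is annihilated by a nonzero section \(\tau\in H^0(Y,L^{q+l})\), for
some \(l\ge0\). Thus every \(s\in H^0(X,f^*L^p\otimes H)\) can be written as
\begin{equation}\label{eq:frame}
\tau s=\sum_{i=1}^ra_ig_i,\qquad a_i\in H^0(Y,L^{p+l}).
\end{equation}
We normalize so that \(\sum|g_i|^2\le1\) and \(|\tau|\le1\), and we put
\(\rho:=\log|\tau|^2\). None of these choices depends on \(p\).

\begin{lemma}\label{lem:determinant}
There are \(c,C>0\) with the following property. Let
\((a_{ij})_{1\le i\le r,\,1\le j\le N}\) be holomorphic sections, not all zero,
of a power of \(L\). Put
\[
U:=\log\sum_{i,j}|a_{ij}|^2,\qquad
Q:=\sum_j\Bigl|\sum_ia_{ij}g_i\Bigr|^2 .
\]
Then \(\int_X(e^U/Q)^c\,d\mu\le C\).
\end{lemma}

\begin{proof}
Let \(W_0\subset X^r\) be the \(r\)-fold fibre product of \(f^{-1}(Y_0)\) over
\(Y_0\). It is smooth and connected. Let \(W\) be a resolution of its closure
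that is an isomorphism over \(W_0\). The determinant
\[
\Delta(x_1,\dots,x_r):=\det\bigl(g_i(x_h)\bigr)_{1\le i,h\le r}
\]
is a holomorphic section of a Hermitian line bundle on \(W\). It is nonzero,
because the \(g_i\) are linearly independent on a general fibre.

Write \(\lambda=\int\lambda_y\,d\lambda_Y(y)\), where
\(\lambda_y=\omega^m|_{X_y}/v\) and \(\lambda_Y=\omega_Y^k/V_Y\). The measure
\(\lambda^{(r)}:=\int\lambda_y^{\otimes r}\,d\lambda_Y(y)\) is a constant
multiple of the smooth form
\(\omega_Y^k\wedge\bigwedge_h\operatorname{pr}_h^*\omega^m\) on \(W\). A small
negative power of \(|\Delta|\) is integrable on \(W\), so
\begin{equation}\label{eq:Delta}
\lambda^{(r)}(\{|\Delta|^2\le\eta\})\le C\eta^c,\qquad\eta>0 .
\end{equation}

Let \(x_1,\dots,x_r\) lie over \(y\in Y_0\). In unit frames, the matrix
\((g_i(x_h))\) has entries of modulus at most one. Cramer's rule gives
\[
|\Delta|^2\sum_i|a_{ij}(y)|^2\le C\sum_h\Bigl|\sum_ia_{ij}(y)g_i(x_h)\Bigr|^2
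\]
for each \(j\). Summing over \(j\), we obtain
\(|\Delta|^2e^{U(y)}\le C\sum_hQ(x_h)\).

Put \(G_\eta:=\{Q\le\eta e^U\}\). If \(U(y)>-\infty\), the last inequality shows
that \((G_\eta\cap X_y)^r\subset\{|\Delta|^2\le C\eta\}\). By Jensen's
inequality and \eqref{eq:Delta},
\[
\lambda(G_\eta)^r\le\int_{Y_0}\lambda_y(G_\eta)^r\,d\lambda_Y(y)
\le\lambda^{(r)}(\{|\Delta|^2\le C\eta\})\le C\eta^c .
\]
By \eqref{eq:mulambda}, \(\mu(G_\eta)\le C\eta^c\) with a smaller \(c\). The
constants do not depend on the \(a_{ij}\). Integrating this bound proves the
lemma, after decreasing \(c\) once more.
\end{proof}

\begin{theorem}[Descent]\label{thm:descent}
There are \(c,C>0\) with the following property. For every integer \(p\ge1\)
and every \(w\in\PSH(X,p\theta+\omega)\), there is
\(U\in\PSH(Y,(p+l)\omega_Y)\) with analytic singularities such that
\[
w\le U-\rho+C,\qquad\int_Xe^{c(U-w)}\,d\mu\le Cp^n .
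\]
\end{theorem}

\begin{proof}
Consider the sections \(s\in H^0(X,f^*L^p\otimes H)\) with
\(\int|s|^2e^{-w}d\mu<\infty\). Let \(s_1,\dots,s_N\) be an orthonormal basis of
this space, and put \(B:=\sum|s_j|^2\). By \Cref{thm:OT} we have \(N\ge1\) and
\[
e^w\le CB,\qquad\int_XBe^{-w}\,d\mu=N\le Cp^n .
\]
Write \(\tau s_j=\sum_ia_{ij}g_i\) as in \eqref{eq:frame}, and define \(U\) and
\(Q\) as in \Cref{lem:determinant}. Then \(U\) is \((p+l)\omega_Y\)-psh and
\(e^\rho B=Q\le e^U\). This gives the first inequality.

Since \(Q\le B\), we have \(e^{U-w}\le(e^U/Q)\cdot Be^{-w}\). For small \(c\),
the Cauchy-Schwarz inequality, \Cref{lem:determinant} and Jensen's inequality
yield
\[
\int_Xe^{c(U-w)}d\mu
\le\Bigl(\int_X(e^U/Q)^{2c}d\mu\Bigr)^{1/2}
\Bigl(\int_X(Be^{-w})^{2c}d\mu\Bigr)^{1/2}\le CN^c\le Cp^n .\qedhere
\]
\end{proof}

\section{Convergence of the coercivity thresholds}\label{sec:threshold}

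In this section we put \(\varepsilon:=t^{1/(n+1)}\) and \(\kappa:=2^{-n}\). Let
\(\varphi\) be a smooth K\"ahler potential for \(\theta_t\), and let
\(\psi\in\mathcal P(Y)\). We say that \(\varphi\) and \(\psi\) are
\emph{matched} if
\begin{equation}\label{eq:matched}
\left|\int_Xu\,\MA_t(\varphi)-\int_Yu\,\MA_Y(\psi)\right|\le\varepsilon
\qquad\text{for all }u\in\mathcal P(Y).
\end{equation}
The following comparison is our main estimate.

\begin{proposition}\label{prop:comparison}
Let \(\varphi\) and \(\psi\) be matched, and put
\(\Lambda:=1+\Ent(\MA_t(\varphi)|\mu)\). Then
\[
|e_t(\varphi)-e_Y(\psi)|\le C\varepsilon\Lambda,\qquad
|J_{t,\chi}(\varphi)-J_{Y,\chi}(\psi)|\le C\varepsilon^\kappa\Lambda+C .
\]
\end{proposition}

\begin{proof}
Normalize \(\sup\varphi=\sup\psi=0\), and put \(\nu:=\MA_t(\varphi)\). Define
\[
\Phi_t(u):=E_t(u)-\int_Xu\,d\nu,\qquad
\Phi_Y(u):=E_Y(u)-\int_Yu\,\MA_Y(\psi).
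\]
By \eqref{eq:concave}, their maxima are \(\Phi_t(\varphi)=e_t(\varphi)\) and
\(\Phi_Y(\psi)=e_Y(\psi)\).

\step{Step 1. The truncation level.}
By \eqref{eq:entbound} and \eqref{eq:matched},
\begin{equation}\label{eq:energies}
\int_X(-\varphi)\,d\nu\le C\Lambda,\qquad
\int_Y(-\psi)\,\MA_Y(\psi)\le C\Lambda .
\end{equation}
Put \(b:=1/\varepsilon\) and \(R:=C_1\varepsilon^{-n}\Lambda\). If \(C_1\) is a
large enough constant, \Cref{lem:truncation} applies to both \(\varphi\) and
\(\psi\). Integrate the resulting inequalities, using \eqref{eq:entbound} and
\eqref{eq:matched} for \(\xi\). We get
\begin{equation}\label{eq:tails}
\int_X(-R-\varphi)_+\,d\nu\le C\varepsilon\Lambda,\qquad
\int_Y(-R-\psi)_+\,\MA_Y(\psi)\le C\varepsilon\Lambda .
\end{equation}
Note that \(tR=C_1\varepsilon\Lambda\). Hence \Cref{lem:binomial}(i) and
\eqref{eq:matched} give
\begin{equation}\label{eq:PhiPhi}
|\Phi_t(u)-\Phi_Y(u)|\le C\varepsilon\Lambda
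\qquad\text{for }u\in\mathcal P(Y)\text{ with }-R\le u\le C .
\end{equation}

\step{Step 2. The lower bound for \(e_t(\varphi)\).}
Let \(\psi^R:=\max(\psi,-R)\). Since \(E_Y\) is nondecreasing,
\eqref{eq:tails} gives \(\Phi_Y(\psi^R)\ge e_Y(\psi)-C\varepsilon\Lambda\). By
\eqref{eq:PhiPhi},
\begin{equation}\label{eq:lower}
e_t(\varphi)\ge\Phi_t(\psi^R)\ge e_Y(\psi)-C\varepsilon\Lambda .
\end{equation}

\step{Step 3. The upper bound for \(e_t(\varphi)\).}
Let \(p:=\lfloor1/t\rfloor\), so that \(p\varphi\in\PSH(X,p\theta+\omega)\).
Apply \Cref{thm:descent} to \(w=p\varphi\), and put
\(u:=U/(p+l)\in\PSH(Y,\omega_Y)\). As \(\varphi\le0\), we have
\begin{equation}\label{eq:upperpt}
\varphi\le\frac p{p+l}\varphi\le u+Ct(1-\rho).
\end{equation}
On the other hand,
\[
(u-\varphi)_+\le\frac{(U-p\varphi)_+}{p+l}+\frac l{p+l}(-\varphi).
\]
Combine the integral bound of \Cref{thm:descent} with \eqref{eq:young} and
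\eqref{eq:energies}. This gives
\begin{equation}\label{eq:upperint}
\int_X(u-\varphi)_+\,d\nu\le Ct\bigl(\Lambda+\log(1/t)\bigr)
\le C\varepsilon\Lambda .
\end{equation}
The same argument with \(\mu\) in place of \(\nu\) gives \(\int u\,d\mu\le C\).
Hence \(\sup u\le C\), by \eqref{eq:skoda}.

Let \(u^R:=\max(u,-R)\in\mathcal P(Y)\). By \eqref{eq:concave},
\eqref{eq:upperpt} and \Cref{lem:binomial}(ii),
\[
E_t(\varphi)-E_t(u^R)\le\int_X(\varphi-u^R)\,\MA_t(u^R)
\le Ct\int_X(1-\rho)\,\MA_t(u^R)\le Ct(1+R)\le C\varepsilon\Lambda .
\]
Moreover \(u^R-\varphi\le(u-\varphi)_++(-R-\varphi)_+\). So
\(\int(u^R-\varphi)\,d\nu\le C\varepsilon\Lambda\), by \eqref{eq:tails} and
\eqref{eq:upperint}. Adding these two bounds and using \eqref{eq:PhiPhi}, we
obtain
\begin{equation}\label{eq:upper}
e_t(\varphi)\le\Phi_t(u^R)+C\varepsilon\Lambda
\le\Phi_Y(u^R)+C\varepsilon\Lambda\le e_Y(\psi)+C\varepsilon\Lambda .
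\end{equation}
Together with \eqref{eq:lower}, this proves the first assertion.

\step{Step 4. The twisted energies.}
By Step 2 and \eqref{eq:upper}, the function \(\psi^R\) maximizes both
\(\Phi_t\) and \(\Phi_Y\) up to an error \(C\varepsilon\Lambda\). Therefore
\eqref{eq:concave} gives
\[
I_t(\varphi,\psi^R)\le C\varepsilon\Lambda,\qquad
I_Y(\psi,\psi^R)\le C\varepsilon\Lambda .
\]
By \eqref{eq:Ecomp} and \eqref{eq:energies}, the numbers \(-E_t(\varphi)\),
\(-E_Y(\psi)\) and \(-E_Y(\psi^R)\) are at most \(C\Lambda\). The same holds for
\(-E_t(\psi^R)\), by \Cref{lem:binomial}(i). We apply \Cref{lem:holder} on \(X\)
and on \(Y\) with \(K=C\Lambda\):
\[
|J_{t,\chi}(\varphi)-J_{t,\chi}(\psi^R)|
+|J_{Y,\chi}(\psi^R)-J_{Y,\chi}(\psi)|\le C+C\varepsilon^\kappa\Lambda .
\]
Finally, \(|J_{t,\chi}(\psi^R)-J_{Y,\chi}(\psi^R)|\le C\varepsilon\Lambda\) by
\Cref{lem:binomial}(i). This proves the second assertion.
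\end{proof}

\begin{theorem}\label{thm:thresholds}
For every fibration \(f\) and all \(\mu\) and \(\chi\) as in
\Cref{sec:prelim}, one has \(\sigma_t(\chi)\to\sigma_Y(\chi)\) as \(t\to0\).
\end{theorem}

\begin{proof}
Fix \(\sigma<\sigma'\). Constants may now depend on these two numbers. By
\Cref{prop:comparison} there is \(\eta=\eta(t)\to0\) such that, for matched
\(\varphi,\psi\) and \(s\in\{\sigma,\sigma'\}\),
\begin{equation}\label{eq:eta}
\bigl|(J_{t,\chi}-se_t)(\varphi)-(J_{Y,\chi}-se_Y)(\psi)\bigr|
\le\eta\Ent(\MA_t(\varphi)|\mu)+C .
\end{equation}
We take \(t\) so small that \(\eta<1\).

\step{Step 1. From the base to the total space.}
Assume that \(\sigma'<\sigma_Y(\chi)\). Let \(\varphi\) be a smooth K\"ahler
potential for \(\theta_t\), and put \(\nu:=\MA_t(\varphi)\). The measure
\(f_*\nu\) is bounded by a multiple of \(\mu_Y\). By \Cref{thm:EGZ}, it equals
\(\MA_Y(\psi)\) for some \(\psi\in\mathcal P(Y)\). Then \(\varphi\) and \(\psi\)
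are matched, and \(\Ent(\nu|\mu)\ge\Ent(f_*\nu|\mu_Y)\). By \eqref{eq:eta} and
\eqref{eq:Jbound},
\begin{align*}
(M_t-\sigma e_t)(\varphi)
&\ge(1-\eta)\Ent(f_*\nu|\mu_Y)+J_{Y,\chi}(\psi)-\sigma e_Y(\psi)-C\\
&\ge(1-\eta)(M_Y-\sigma'e_Y)(\psi)
+\bigl((1-\eta)\sigma'-\sigma-C\eta\bigr)e_Y(\psi)-C .
\end{align*}
For small \(t\), the last line is bounded below. Hence
\(\liminf\sigma_t(\chi)\ge\sigma_Y(\chi)\).

\step{Step 2. From the total space to the base.}
Assume that \(\sigma'<\limsup\sigma_t(\chi)\). Then \(M_t-\sigma'e_t\ge-C_t\)
for arbitrarily small values of \(t\). Fix one of them. Let
\(\psi\in\mathcal P(Y)\) have finite entropy, and write \(\MA_Y(\psi)=g\mu_Y\).

Choose smooth positive probability densities \(g_j\) on \(X\) that converge to
\(g\circ f\) in the Orlicz space \(L\log L(\mu)\). Then
\(\Ent(g_j\mu|\mu)\to\Ent(g\mu_Y|\mu_Y)\). By \eqref{eq:skoda} and H\"older's
inequality for Orlicz spaces, \(\int u\,(g_j-g\circ f)\,d\mu\to0\) uniformly in
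\(u\in\mathcal P(Y)\). Solve \(\MA_t(\varphi)=g_j\mu\) by Yau's theorem
\cite{Yau78}, with \(j\) large. The solution is matched with \(\psi\), and its
entropy exceeds that of \(\psi\) by at most one. By \eqref{eq:eta},
\[
(1+\eta)\Ent(g\mu_Y|\mu_Y)+J_{Y,\chi}(\psi)-\sigma'e_Y(\psi)\ge-C_t .
\]
With \eqref{eq:Jbound}, this gives
\((1+\eta)M_Y\ge(\sigma'-C\eta)e_Y-C_t\) on \(\mathcal P(Y)\). If \(t\) was
chosen small enough, then \(M_Y-\sigma e_Y\) is bounded below. Hence
\(\sigma_Y(\chi)\ge\limsup\sigma_t(\chi)\).
\end{proof}

\begin{proof}[Proof of \Cref{thm:A}]
Take \(\chi\in c_1(D)\) and \(\mu\) with \(\Ric\mu=-f^*\chi\). Then apply
\Cref{thm:thresholds} and \Cref{thm:CC}.
\end{proof}

\section{Adiabatic limits of delta invariants}\label{sec:delta}

We now apply \Cref{thm:descent} to unbounded potentials. The notation is that
of \Cref{subsec:delta}.

\begin{theorem}[implies \Cref{thm:B}]\label{thm:S}
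For every prime divisor \(F\) over \(X\),
\[
|S_t(F)-S_L(F)|\le Ct\,A_X(F),
\]
where \(C\) is independent of \(F\) and \(t\).
\end{theorem}

\begin{proof}
Put \(A:=A_X(F)\). Let \(U\) have analytic singularities, let \(w\) be
quasi-psh, and suppose that \(e^{c(U-w)}\in L^1(\mu)\). Near a general point of
\(F=\{z=0\}\), the measure \(\pi^*\mu\) has density comparable to
\(|z|^{2A-2}\). There we also have \(U=\ord_F(U)\log|z|^2+O(1)\) and
\(w\le\ord_F(w)\log|z|^2+O(1)\). Integrability thus forces
\begin{equation}\label{eq:ord}
\ord_F(w)-\ord_F(U)\le A/c .
\end{equation}
Taking \(U=0\) and using \eqref{eq:skoda} and \eqref{eq:volumes}, we find
\(C_2\) such that \(a_t(x)=a_Y(x)=0\) for \(x>C_2A\).

\step{Step 1. The lower bound.}
Every \(u\in\PSH(Y,\omega_Y)\) is \(\theta_t\)-psh. The identities
\eqref{eq:push} and \eqref{eq:expand} hold for non-pluripolar products, by
truncation. They give \(\int\MA_t(u)\ge(1-Ct)\int\MA_Y(u)\). Hence
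\(a_t\ge a_Y-Ct\), by \eqref{eq:volumes}.

\step{Step 2. The upper bound.}
Let \(0\le x\le C_2A\), and let \(\varphi\in\PSH(X,\theta_t)\) satisfy
\(\ord_F(\varphi)\ge x\). Put \(p:=\lfloor1/t\rfloor\), apply
\Cref{thm:descent} to \(p\varphi\), and set \(u:=U/(p+l)\). By \eqref{eq:ord},
\[
\ord_F(u)\ge\frac{px-A/c}{p+l}\ge x-CtA .
\]
The functions \(p\varphi+\rho\) and \(U\) are psh with respect to the K\"ahler
form \(\Omega:=(p+q+l)\theta+\omega\), and \(p\varphi+\rho\le U+C\). Moreover
\(\Omega+dd^c(p\varphi+\rho)\ge p(\theta_t+dd^c\varphi)\). Multilinearity and
monotonicity of non-pluripolar masses give
\begin{align*}
p^nV_t\int_X\MA_t(\varphi)
&\le\int_X\bigl\langle((p+l)\theta_u+q\theta+\omega)^n\bigr\rangle\\
&\le\binom nk p^kvV_Y\int_Y\MA_Y(u)+Cp^{k-1}.
\end{align*}
Since \(pt=1+O(t)\), we have \(p^nV_t=\binom nkp^kvV_Y(1+O(t))\). Therefore
\(\int\MA_t(\varphi)\le\int\MA_Y(u)+Ct\). Extend \(a_Y\) by \(1\) to negative
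arguments. By \eqref{eq:volumes}, we have shown that
\[
a_t(x)\le a_Y(x-CtA)+Ct .
\]

Integrating the bounds of Steps 1 and 2 over \([0,C_2A]\) proves the theorem.
Dividing by \(A\) and taking suprema over \(F\) gives \Cref{thm:B}.
\end{proof}

\begin{proof}[Proof of \Cref{cor:C}]
Neither \(\sigma_Y(0)\) nor \(\delta(f,L)\) depends on \(\omega\). To compare
them, we may take \(\omega\) in an ample class. Then \Cref{thm:thresholds},
\Cref{thm:Zhang} and \Cref{thm:B} give
\begin{equation}\label{eq:deltaY}
\sigma_Y(0)=\lim_{t\to0}\sigma_t(0)=\lim_{t\to0}\delta(X,\beta_t)=\delta(f,L).
\end{equation}
If \(K_X\equiv af^*L\), choose \(\chi=a\omega_Y\). Then \(J_{Y,\chi}=ae_Y\), so
\(\sigma(Y,L)=\sigma_Y(0)+a\). The remaining assertions follow from
\Cref{thm:A} with \(a=-1\).
\end{proof}

We end with an example where the base is a surface and there are singular
fibres.

\begin{example}[K3 fibrations over \(\mathbb P^2\)]
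Let \(j\in\{1,2\}\), and let \(X\subset\mathbb P^2\times\mathbb P^3\) be a
general hypersurface of bidegree \((j,4)\). Let \(f:X\to\mathbb P^2\) be the
projection and \(L=\mathcal O(1)\). Then \(K_X=(j-3)f^*L\), so the canonical
class is not nef. Quartic surfaces with a singularity other than \(A_1\) or
\(A_2\) form a set of codimension at least three. Hence every fibre has at
worst these singularities.

Locally on the base, the density of \(\mu_Y\) is comparable to
\(|\int_{X_y}\Omega_y\wedge\overline{\Omega_y}|\), where \(\Omega_y\) is a
relative holomorphic \(2\)-form. This function is locally bounded, because the
family has a simultaneous crepant resolution after a finite base change
\cite{Art74}. Thus \(\mu_Y\le C\omega_{\rm FS}^2\).

The K-energy of \(\mathbb P^2\) is bounded below on potentials of finite energy
\cite{BBEGZ19}. In the class \(c_1(L)\), this says that the entropy relative to
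\(\omega_{\rm FS}^2\) is at least \(3e_Y-C\). Hence \(\sigma_Y(0)\ge3\), and
\[
\sigma(\mathbb P^2,L)=\sigma_Y(0)+j-3\ge j>0 .
\]
By \Cref{thm:A}, for every K\"ahler form \(\omega\) on the fourfold \(X\), the
class \(f^*c_1(L)+t\{\omega\}\) contains a cscK metric for all small \(t>0\).
\end{example}

\begin{thebibliography}{BBEGZ19}

\bibitem[Amb04]{Amb04} F. Ambro, \emph{Shokurov's boundary property},
J. Differential Geom. 67 (2004).

\bibitem[Art74]{Art74} M. Artin, \emph{Algebraic construction of Brieskorn's
resolutions}, J. Algebra 29 (1974).

\bibitem[BB17]{BB17} R. Berman, B. Berndtsson, \emph{Convexity of the K-energy
on the space of K\"ahler metrics and uniqueness of extremal metrics},
J. Amer. Math. Soc. 30 (2017).

\bibitem[BBEGZ19]{BBEGZ19} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj,
A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log
Fano varieties}, J. Reine Angew. Math. 751 (2019).

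\bibitem[BJ20]{BJ20} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and
K-stability}, Adv. Math. 365 (2020).

\bibitem[Bou02]{Bou02} S. Boucksom, \emph{On the volume of a line bundle},
Internat. J. Math. 13 (2002).

\bibitem[BEGZ10]{BEGZ10} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi,
\emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205
(2010).

\bibitem[BHJ17]{BHJ17} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform
K-stability, Duistermaat-Heckman measures and singularities of pairs},
Ann. Inst. Fourier 67 (2017).

\bibitem[Che00]{Che00} X. Chen, \emph{On the lower bound of the Mabuchi energy
and its application}, Int. Math. Res. Not. (2000).

\bibitem[CC21]{CC21} X. Chen, J. Cheng, \emph{On the constant scalar curvature
K\"ahler metrics (II): existence results}, J. Amer. Math. Soc. 34 (2021).

\bibitem[DDL25]{DDL25} T. Darvas, E. Di Nezza, C. H. Lu, \emph{Relative
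pluripotential theory on compact K\"ahler manifolds}, Pure Appl. Math. Q. 21
(2025).

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[Dem12]{Dem12} J.-P. Demailly, \emph{Analytic methods in algebraic
geometry}, International Press, 2012.

\bibitem[DR19]{DR19} R. Dervan, J. Ross, \emph{Stable maps in higher
dimensions}, Math. Ann. 374 (2019).

\bibitem[DS21]{DS21} R. Dervan, L. M. Sektnan, \emph{Optimal symplectic
connections on holomorphic submersions}, Comm. Pure Appl. Math. 74 (2021).

\bibitem[DGL21]{DGL21} E. Di Nezza, V. Guedj, C. H. Lu, \emph{Finite entropy vs
finite energy}, Comment. Math. Helv. 96 (2021).

\bibitem[EGZ09]{EGZ09} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular
K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Fin04]{Fin04} J. Fine, \emph{Constant scalar curvature K\"ahler
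metrics on fibred complex surfaces}, J. Differential Geom. 68 (2004).

\bibitem[Fin07]{Fin07} J. Fine, \emph{Fibrations with constant scalar curvature
K\"ahler metrics and the CM-line bundle}, Math. Res. Lett. 14 (2007).

\bibitem[FL26]{FL26} F. T.-H. Fong, J. Liu, \emph{Gromov-Hausdorff convergence
of constant scalar curvature K\"ahler metrics near the canonical class},
arXiv:2610.21934.

\bibitem[FO18]{FO18} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano
varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem[GZ05]{GZ05} V. Guedj, A. Zeriahi, \emph{Intrinsic capacities on
compact K\"ahler manifolds}, J. Geom. Anal. 15 (2005).

\bibitem[GZ17]{GZ17} V. Guedj, A. Zeriahi, \emph{Degenerate complex
Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem[Hat22]{Hat22} M. Hattori, \emph{On K-stability of Calabi-Yau
fibrations}, arXiv preprint, 2022.

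\bibitem[Hon99]{Hon99} Y.-J. Hong, \emph{Constant Hermitian scalar curvature
equations on ruled manifolds}, J. Differential Geom. 53 (1999).

\bibitem[JSS19]{JSS19} W. Jian, Y. Shi, J. Song, \emph{A remark on constant
scalar curvature K\"ahler metrics on minimal models}, Proc. Amer. Math. Soc.
147 (2019).

\bibitem[PSWZ26]{PSWZ26} K. Pang, H. Sun, Z. Wang, X. Zhou, \emph{Capacity
stability of complex Monge-Amp\`ere equations with moving prescribed
singularities}, arXiv preprint, July 2026.

\bibitem[SD22]{SD22} Z. Sj\"ostr\"om Dyrefelt, \emph{Existence of cscK metrics
on smooth minimal models}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 23 (2022).

\bibitem[Son20]{Son20} J. Song, \emph{Nakai-Moishezon criterions for complex
Hessian equations}, arXiv preprint, 2020.

\bibitem[WN19]{WN19} D. Witt Nystr\"om, \emph{Monotonicity of non-pluripolar
Monge-Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019).

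\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact
K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl.
Math. 31 (1978).

\bibitem[Zha21]{Zha21} K. Zhang, \emph{Continuity of delta invariants and
twisted K\"ahler-Einstein metrics}, Adv. Math. 388 (2021).

\bibitem[Zha24]{Zha24} K. Zhang, \emph{A quantization proof of the uniform
Yau-Tian-Donaldson conjecture}, J. Eur. Math. Soc. 26 (2024).

\end{thebibliography}
\end{document}
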